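\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}
\title[The sharp exponent in Weyl's law]{The sharp exponent in Weyl's law for surfaces of revolution and in the lattice point problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the remainder in Weyl's law on rotationally symmetric spheres and disks, and the related remainder in the planar lattice point problem. The conjectured bound in both problems is $O(\lambda^{1/2+\eps})$, while the best general exponent is about $0.63$. We prove the conjectured bound, for all large $\lambda$, for an explicit family of real-analytic metrics, for almost every surface of revolution satisfying the twist condition, and for almost every smooth convex planar domain. The main tool is a large values estimate for double exponential sums whose phase depends on finitely many random parameters.
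\end{abstract}
\maketitle

\section{Introduction}

Let $N(\lambda)$ count the Laplace eigenvalues of a compact surface which are at most $\lambda^2$, and let $R(\lambda)$ be what remains after the Weyl terms are subtracted. When the geodesic flow is integrable, estimating $R(\lambda)$ is a variant of the Gauss circle problem. Sher \cite{sher} uses the asymptotics of the Bessel phase to compare the two problems for the Dirichlet disk, and poses two questions. One is P\'olya's conjecture, since proved for the disk \cite{flps} and for simply connected planar domains \cite{tw}. The other asks for the best possible bound on $R(\lambda)$.

The expected answer is Hardy's bound $O(\lambda^{1/2+\eps})$. The exponent $2/3$ is classical, for the disk \cite{kf} and for surfaces of revolution \cite{cdv}. Huxley \cite{huxley} obtained $131/208+\eps$ for lattice points in smooth convex domains, and this was transferred to the disk in \cite{gmww}. For the circle, Li and Yang \cite{ly} give $0.6289\ldots$. The exponent $1/2$ is known in mean square, by Kendall \cite{kendall} for translates of a convex domain and by Bleher \cite{bleher} for surfaces of revolution. The pointwise bound $O(\lambda^{1/2+\eps})$ is known for lattice points under a parabola \cite{popov,cp}. We know of no earlier smooth compact surface, or smooth convex domain of positive curvature, for which it had been proved.

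This paper proves Hardy's bound in two situations:
\begin{itemize}
\item for an explicit family of analytic metrics on the sphere and on the disk;
\item for almost every member of a natural class, in both the spectral problem and the lattice point problem.
\end{itemize}
No exceptional values of $\lambda$ are removed in either case.

To state the results, consider the smooth metrics on $S^2$ given by
\begin{equation}\label{eq:metric}
g=r_0^2\big(f(\cos t)^2\,dt^2+\sin^2t\,d\vartheta^2\big),\qquad f(v)=1+(1-v^2)q(v)>0,
\end{equation}
where $r_0>0$ and $q\in C^\infty[-1,1]$. These are surfaces of revolution with a single, nondegenerate equator. We put $R(\lambda)=N(\lambda)-\Area(S^2)\lambda^2/4\pi$. If $q$ is even, the half $\mathbb D=\{t\le\pi/2\}$ is a disk with geodesic boundary. For its Dirichlet counting function $N_D$ we put
\[R_D(\lambda)=N_D(\lambda)-\frac{\Area(\mathbb D)}{4\pi}\lambda^2+\frac{\operatorname{Length}(\partial\mathbb D)}{4\pi}\lambda .\]

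\begin{theorem}\label{thm:explicit}
Let $\gamma>-1$, $\gamma\ne0$, and $g=(1+\gamma\sin^2t)^2dt^2+\sin^2t\,d\vartheta^2$. Then for every $\eps>0$,
\[N(\lambda)=\big(1+\tfrac23\gamma\big)\lambda^2+O(\lambda^{1/2+\eps}),\qquad
N_D(\lambda)=\big(\tfrac12+\tfrac13\gamma\big)\lambda^2-\tfrac12\lambda+O(\lambda^{1/2+\eps}).\]
\end{theorem}

For a general metric \eqref{eq:metric}, define a smooth even function $\phi$ on $[-r_0,r_0]$ by
\begin{equation}\label{eq:phi}
\phi(r_0c)=r_0+\frac{r_0}{\pi}\int_{v^2\le1-c^2}q(v)\sqrt{1-c^2-v^2}\,dv .
\end{equation}
Then $\phi(c)-|c|$ is the radial action of a unit speed geodesic with angular momentum $c$. We call $g$ a \emph{twist metric} if $\phi''$ never vanishes. Its \emph{length function} is the even function
\[G(\theta)=\phi(c)-\theta c,\qquad\theta=\phi'(c).\]
The name reflects the fact that the one-parameter families of closed geodesics have lengths $2\pi xG(y/x)$, with $x,y$ integers.

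We use $G$ as a coordinate on the space of metrics. Fix a twist metric, and extend its length function to a smooth even function $G_0$ on a slightly larger interval. Every small even perturbation of $G_0$ restricts to the length function of a twist metric with $q$ even (Appendix~\ref{app:abel}). We consider
\[G_a(\theta)=G_0(\theta)+\sum_{j\ge0}a_j\theta^{2j}.\]

\begin{theorem}\label{thm:generic} There is an absolute constant $C$ such that the following hold for every $G_0$.
\begin{enumerate}
\item Let $k\ge1$ and $a_j=0$ for $j>k$. For almost every sufficiently small $(a_0,\dots,a_k)$, every twist metric with length function $G_a$ satisfies $R(\lambda)=O(\lambda^{1/2+C/k})$.
\item Let the $a_j$ be independent and uniformly distributed on $[-\delta/j!,\delta/j!]$, with $\delta$ small. Almost surely, every twist metric with length function $G_a$ satisfies $R(\lambda)=O(\lambda^{1/2+\eps})$ for all $\eps>0$.
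\end{enumerate}
When $q$ is even, the same bounds hold for $R_D(\lambda)$.
\end{theorem}

The method also settles the generic case of the lattice point problem itself.

\begin{theorem}\label{thm:lattice}
There are smooth functions $h_1,h_2,\dots$ on $\R^2\setminus0$, homogeneous of degree one, with the following property. Let $H_0$ be the support function of a convex domain which contains the origin and has smooth boundary of positive curvature. Let $\delta_j>0$ be so small that, whenever $|a_j|\le\delta_j$, the series $H=H_0+\sum a_jh_j$ converges in $C^\infty$ to the support function of another such domain $\Omega$. If the $a_j$ are independent and uniformly distributed on $[-\delta_j,\delta_j]$, then almost surely
\[\#(\Z^2\cap\lambda\Omega)=\Area(\Omega)\lambda^2+O(\lambda^{1/2+\eps})\quad\text{for all }\eps>0 .\]
\end{theorem}

The exponent $1/2$ is optimal. For convex domains this is classical \cite{ikkn}. For twist metrics, Bleher \cite{bleher} expands $\lambda^{-1/2}R(\lambda)$ as an almost periodic function whose frequencies are the lengths $2\pi xG(y/x)$. The meridians contribute a nonzero coefficient if no other of these lengths equals theirs. This is so for $\gamma>0$ in Theorem~\ref{thm:explicit}, and for all $a$ outside countably many hyperplanes in Theorem~\ref{thm:generic}. Our results do not apply to the Euclidean disk or to the circle, and those two cases remain open.

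Theorem~\ref{thm:explicit} rests on the observation that its metrics have a parabola as their action curve. The other two theorems come from the following estimate. Throughout, $e(t)=e^{2\pi it}$.

\begin{theorem}\label{thm:large}
Let $0<\eps<1$, $k=2\lceil1/\eps\rceil+5$ and $C_0\ge1$. Suppose that $\Lambda,W\ge1$, $0<\eta\le C_0$ and $W\le C_0\Lambda^{1/2}\eta$. For $w=(x,y)\in\Z^2$ with $W\le x<2W$ and $\eta\le y/x<2\eta$, fix complex numbers $|c_w|\le1$ and real numbers $|F_0(w)|\le C_0W$. For $a\in[-1,1]^{k+1}$ and intervals $I\subset[\eta,2\eta)$, set
\[F_a(w)=F_0(w)+\sum_{j=0}^ka_jx(y/x)^{2j},\qquad S_I=\sum_{w:\ y/x\in I}c_w\,e(\lambda F_a(w)).\]
Then, outside a set of $a$ of measure $O_{\eps,C_0}(\Lambda^{-\eps})$,
\[|S_I|\le W^{3/2}\Lambda^{2\eps}\quad\text{for all $I$ and all }\lambda\in[\Lambda,2\Lambda].\]
\end{theorem}

The point is that Hardy's bound needs only $|S_I|\lesssim W^{3/2}$, whereas the typical size is at most $W$. Moments of bounded order can therefore pay for the supremum over $\lambda$. If $S_I$ is large, then either several separated subarcs of $I$ have large sums at once, or one short subarc does. This is the broad--narrow dichotomy of Bourgain and Guth \cite{bg}. We treat the first case by testing against polynomials, in the manner of Linnik's lemma and of \cite{ggpry}. For the second we use the decoupling theorem of Bourgain, Demeter and Guth \cite{bdg}. Only even powers of $y/x$ are available, because geodesics are reversible. Much of the work is needed because these powers give little randomness near the meridians, where $\eta$ is small.

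Section~\ref{sec:app} proves Theorem~\ref{thm:explicit} and deduces Theorems~\ref{thm:generic} and~\ref{thm:lattice} from Theorem~\ref{thm:large}. Sections~\ref{sec:broad} and~\ref{sec:narrow} prove the two mean value estimates, and Section~\ref{sec:large} combines them. Appendix~\ref{app:tools} states the results on exponential sums which we quote. Appendix~\ref{app:abel} recovers a metric from its length function.

\section{Applications and examples}\label{sec:app}

\subsection{From eigenvalues to exponential sums}
Label the eigenvalues of \eqref{eq:metric} as $\lambda_{n,m}^2$, where $n\in\Z$ is the angular momentum and $m\ge0$ is the number of nodal parallels. Colin de Verdi\`ere's theorem \cite{cdv} (see also \cite{bleher}) states that
\[\lambda_{n,m}=\mu_{n,m}+O\big((1+|n|+m)^{-1}\big),\]
where $\mu=\mu_{n,m}$ solves $\mu\phi(n/\mu)-|n|=m+\frac12$. The left side of this equation vanishes at $\mu=|n|/r_0$ and increases with $\mu$. When $q$ is even, the Dirichlet eigenvalues of $\mathbb D$ are those with $m$ odd.

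Put $t_n=\lambda\phi(n/\lambda)-|n|$ and $\psi(t)=t-\lfloor t\rfloor-\frac12$. For $|n|\le r_0\lambda$, the number of $m$ with $\mu_{n,m}\le\lambda$ is $t_n-\psi(t_n+\frac12)$. The number of odd such $m$ is $\frac12t_n-\frac14-\psi(\frac12t_n+\frac14)$. By the trapezoid rule,
\[\sum_{|n|\le r_0\lambda}t_n=\lambda^2\int_{-r_0}^{r_0}(\phi(c)-|c|)\,dc+O(1)=\frac{\Area(S^2)}{4\pi}\lambda^2+O(1).\]
Passing from $\mu_{n,m}$ to $\lambda_{n,m}$ amounts to changing $\lambda$ by $O(1/\lambda)$, which changes the Weyl terms by $O(1)$. So it suffices to bound
\[D_\kappa(\lambda)=\sum_{|n|\le r_0\lambda}\psi\Big(\frac{t_n+1/2}{\kappa}\Big),\]
with $\kappa=1$ for $R$ and $\kappa=2$ for $R_D$.

\begin{proposition}\label{prop:reduce}
For a twist metric, large $\Lambda$ and $\lambda\in[\Lambda,2\Lambda]$,
\[|D_\kappa(\lambda)|\lesssim\Lambda^{1/2}(\log\Lambda)^2\Big(1+\max W^{-3/2}\Big|\sum_{\substack{W\le x<2W,\ y/x\in I\\ y\equiv x\ (\mathrm{mod}\ \kappa)}}c_x\,e\big(\kappa^{-1}\lambda xG(y/x)\big)\Big|\Big).\]
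The maximum is over powers of two $W\ge1$ and $\eta\lesssim1$ with $W\lesssim\Lambda^{1/2}\eta$, over intervals $I\subset[\eta,2\eta)$ in the domain of $G$, and over $O(\log\Lambda)$ sequences $|c_x|\le1$. These sequences depend only on $\Lambda$, $W$ and $\kappa$.
\end{proposition}

\begin{proof}
The summand in $D_\kappa$ is even in $n$, and the terms with $|n|\le2\Lambda^{1/2}$ contribute $O(\Lambda^{1/2})$. Split the remaining positive $n$ into blocks $N<n\le\min(2N,r_0\lambda)$, where $N\ge\Lambda^{1/2}$ is a power of two. Apply Theorem~\ref{thm:vaaler} with $X=N\Lambda^{-1/2}$. Each block is then bounded by $O(\Lambda^{1/2})$ plus boundedly many sums
\[\Big|\sum_{1\le x\le X}\gamma_xE_x\Big|,\qquad|\gamma_x|\lesssim\frac1x,\qquad E_x=\sum_ne\big(x(t_n+\tfrac12)/\kappa\big).\]

Apply Theorem~\ref{thm:vdc} to $E_x$, with $F=xN^2/\lambda$. The stationary points satisfy $\phi'(n/\lambda)=y/x$ with $y\equiv x\pmod\kappa$. Since $G''=-1/\phi''$, we get
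\[E_x=\Big(\frac{\kappa\lambda}{x}\Big)^{1/2}e\Big(\frac x{2\kappa}\pm\frac18\Big)\sum_y|G''(y/x)|^{1/2}e\big(\kappa^{-1}\lambda xG(y/x)\big)+O\big((\lambda/x)^{1/2}+\log\lambda\big).\]
Here $y/x$ ranges over an interval which does not depend on $x$. The errors contribute $O(\Lambda^{1/2})$ per block.

Since $\phi'$ is odd and $\phi''\ne0$, we have $|y/x|\asymp N/\Lambda$, so that $X\asymp\Lambda^{1/2}|y/x|$. Since $G$ is even, we may take $y>0$. Now split $x$ and $y/x$ dyadically, and remove $|G''|^{1/2}$ by partial summation in $y/x$.
\end{proof}

\subsection{The explicit example}
\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Here $r_0=1$ and $q=\gamma$, so $\Area(S^2)=4\pi(1+\frac23\gamma)$ and
\[\phi(c)=1+\frac\gamma2(1-c^2),\qquad G(\theta)=1+\frac\gamma2+\frac{\theta^2}{2\gamma}.\]
The sum in Proposition~\ref{prop:reduce} is at most $\sum_x|T_x|$, where $T_x=\sum_ye(\lambda y^2/(2\gamma\kappa x))$ and $y$ runs over a progression of step $\kappa$ and length $O(W)$. We estimate it by the divisor argument familiar from the parabola problem \cite{popov,cp}.

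Let $Y=\lambda\kappa/\gamma$, and let $\|\cdot\|$ be the distance to $\Z$. Weyl differencing gives
\[|T_x|^2\lesssim W+\sum_{1\le v\lesssim W}\min\big(W,\|Yv/x\|^{-1}\big).\]
Fix $v$ and $\delta\in[1/W,1]$. If $\|Yv/x\|\le\delta$, then $x$ divides an integer within $2W\delta$ of $Yv$. That integer is nonzero, because $W\lesssim\lambda^{1/2}$. By the divisor bound there are $O(\lambda^\eps W\delta)$ such $x$. Summing over dyadic $\delta$ and over $v$ gives $\sum_x|T_x|^2\lesssim\lambda^{2\eps}W^2$. Hence $\sum_x|T_x|\lesssim\lambda^\eps W^{3/2}$, as required.
\end{proof}

\subsection{Almost every surface of revolution}
\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Fix $\eps$, and let $k(\eps)$ be the integer in Theorem~\ref{thm:large}. Suppose that $a_0,\dots,a_{k(\eps)}$ are among the random coefficients. Freeze the others and include them, together with $G_0$, in $F_0$. Put $c_w=F_0(w)=0$ if $y/x$ is outside the domain of $G_0$.

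The constants in Proposition~\ref{prop:reduce} are uniform for small $a$. For each power of two $\Lambda$, that proposition involves $O(\log^3\Lambda)$ choices of $W$, $\eta$ and $(c_x)$. Apply Theorem~\ref{thm:large} to each of them, with $\Lambda/\kappa$ in place of $\Lambda$. The exceptional sets have total measure $O(\Lambda^{-\eps}\log^3\Lambda)$, which is summable over powers of two. By the Borel--Cantelli lemma and Fubini's theorem,
\[D_\kappa(\lambda)=O(\lambda^{1/2+3\eps})\quad\text{for almost every }a.\]
In part (1) we may take $\eps\asymp1/k$. For bounded $k$ the claim follows from the trivial bound $D_\kappa=O(\lambda)$. In part (2) we let $\eps\to0$ along a sequence.
\end{proof}

\subsection{Almost every convex domain}
\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
The axes and diagonals divide $\R^2\setminus0$ into eight half-open sectors. Each is carried onto $\{x>0,\ 1\le y/x<2\}$ by an element of $GL_2(\Z)$. For each sector and each $j\ge0$, extend the function $x(y/x)^{2j}$ from that sector to a smooth homogeneous function on $\R^2\setminus0$. These extensions are the $h_i$.

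We use the standard smoothing argument. Let $\varrho\ge0$ be an even bump function of integral one, let $\varrho_\delta=\delta^{-2}\varrho(\cdot/\delta)$, and take $\delta=\Lambda^{-1/2+\eps}$. The number $\#(\Z^2\cap\lambda\Omega)$ lies between the values at $\lambda\pm C\delta$ of
\[N_\delta(\lambda)=\sum_{w\in\Z^2}(1_{\lambda\Omega}*\varrho_\delta)(w).\]
This costs $O(\Lambda^{1/2+\eps})$ in the main term. Let $r(w)$ be the radius of curvature of $\partial\Omega$ at the point with normal $w$. For $\lambda\asymp\Lambda$, Poisson summation and stationary phase give
\[N_\delta(\lambda)=\Area(\Omega)\lambda^2+\frac{\lambda^{1/2}}\pi\operatorname{Re}\sum_{0<|w|\le\Lambda^{1/2}}\frac{r(w)^{1/2}\hat\varrho(\delta w)}{|w|^{3/2}}\,e\big(\lambda H(w)-\tfrac38\big)+O(1).\]
Split the sum by sector and dyadically in $x$, and remove $r(w)^{1/2}$ by partial summation in $y/x$. In each sector, freeze all parameters except the first $k+1$ belonging to that sector. Theorem~\ref{thm:large} applies with $\eta=1$, and the Borel--Cantelli lemma finishes the proof as before.
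\end{proof}

\section{Mean values for separated arcs}\label{sec:broad}

We now begin the proof of Theorem~\ref{thm:large}. Constants may depend on $\eps$ and $C_0$, and we may assume that $\Lambda$ is large. The trivial bound is
\begin{equation}\label{eq:trivial}
|S_I|\lesssim W(1+W|I|).
\end{equation}
So we may also assume that $W\ge\Lambda^\eps$ and $\eta\ge W^{-1/2}$.

Define $u$ and $A$ by $W^{-u}=\min(\eta,1)$ and $W^A=C_0^4\Lambda W$. The hypothesis $W\le C_0\Lambda^{1/2}\eta$ gives
\begin{equation}\label{eq:A}
0\le u\le\tfrac12,\qquad 3+2u\le A\le1/\eps+2 .
\end{equation}
Put $n_*=\lceil1/\eps\rceil+3$, so that $n_*\ge A+1$ and $k=2n_*-1$. Let $M$ be a large integer, to be chosen in terms of $\eps$.

An \emph{arc of scale $b$} is a subinterval of $[\eta,2\eta)$ of length $\rho=\eta W^{u-b}\asymp W^{-b}$. In this section and the next, $u\le b\le\frac12$, and $\lambda\in[\Lambda,2\Lambda]$ is fixed. We write
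\[\sigma=b+u,\qquad s=(y/x)^2 .\]
An arc of scale $b$ contains $O(W^{2-b})$ points $w$, and on it $s$ ranges over an interval of length $\asymp\rho\eta\asymp W^{-\sigma}$. We absorb $e(\lambda F_0(w))$ into $c_w$. All our estimates are uniform in the coefficients $|c_w|\le1$.

Fix a Schwartz function $0\le\omega_0\le1$ which is positive on $[-1,1]$ and has Fourier transform supported in $[-1,1]$. Put $\omega(a)=\prod_j\omega_0(a_j)$. Expanding an even power of $\omega S$ and integrating in $a$, we see that an even moment is bounded by a constant times the number of solutions of
\begin{equation}\label{eq:system}
\Big|\sum_i(x_is_i^j-x_i's_i'^j)\Big|\lesssim\Lambda^{-1},\qquad0\le j\le k .
\end{equation}

\begin{proposition}\label{prop:broad}
Suppose that $9b+5u<4$. There is an integer $1\le n\le n_*$, depending only on $A,b,u$, with the following property. If $\tau_1,\dots,\tau_n$ are arcs of scale $b$ which are at least $\rho$ apart and lie in an interval of length $M\rho$, then
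\[\int_{[-1,1]^{k+1}}\prod_{i=1}^n|S_{\tau_i}|^2\,da\lesssim W^{3n-A-b+u}.\]
\end{proposition}

Order the arcs from right to left. Let $[t]_L=\max(0,\min(t,L))$, and set
\[t_m=A-(2m-1)\sigma,\qquad z_m=[t_m]_{1-u}+[t_m+\sigma]_{1-b+u}.\]

\begin{lemma}\label{lem:count}
Let $m\le n_*$ and $Y_0,\dots,Y_{2m-1}\in\R$. The number of $(w_1,\dots,w_m)$, with $y_i/x_i\in\tau_i$, such that
\[\Big|\sum_{i\le m}x_is_i^j-Y_j\Big|\lesssim\Lambda^{-1}\qquad(0\le j\le2m-1)\]
is $O\big(\prod_{i\le m}W^{2-b-z_i}\big)$.
\end{lemma}

\begin{proof}
Once $w_m$ is fixed, the other points satisfy a system of the same form. By induction, it suffices to show that $w_m$ takes $O(W^{2-b-z_m})$ values.

Take two solutions $(w_i)$ and $(w_i')$, and let
\[P(s)=\prod_{i<m}(s-s_i)(s-s_i').\]
On the range of $s$ belonging to $\tau_m$ we have $|P|\asymp(\rho\eta)^{2m-2}$. If $m\ge2$, then also $-P'/P\asymp(\rho\eta)^{-1}$ there, because all the zeros of $P$ lie to the right. Test the difference of the two systems against $P(s)(s-s_m')$ and against $P(s)$. This gives
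\begin{equation}\label{eq:test}
|x_mP(s_m)(s_m-s_m')|\lesssim\Lambda^{-1},\qquad|x_mP(s_m)-x_m'P(s_m')|\lesssim\Lambda^{-1}.
\end{equation}
The first inequality says that $|s_m-s_m'|\lesssim\rho\eta W^{-t_m}$. The second then gives $|x_m-x_m'|\lesssim W^{1-t_m}$. As $y=x\sqrt s$, we obtain $|y_m-y_m'|\lesssim W^{1-u-t_m}$. Also $y_m\lesssim W^{1-u}$. So $y_m$ takes $O(W^{1-u-[t_m]_{1-u}})$ values.

Now suppose that $y_m=y_m'=y$, so that $x_m=y/\sqrt{s_m}$. Then $x_m$ lies in an interval of length $O(W\rho/\eta)=O(W^{1-b+u})$. If $m=1$, then \eqref{eq:test} gives $x_m=x_m'$. If $m\ge2$, the logarithmic derivative of $s^{-1/2}P(s)$ is at most $-c/(\rho\eta)$, with $c>0$. The second inequality in \eqref{eq:test} therefore gives
\[|s_m-s_m'|\lesssim\rho\eta\,W^{-t_m-\sigma},\qquad\text{and hence}\qquad|x_m-x_m'|\lesssim W^{1-b+u-t_m-\sigma}.\]
So for each $y$ there are $O(W^{1-b+u-[t_m+\sigma]_{1-b+u}})$ values of $x_m$. Multiplying the two counts proves the lemma.
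\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:broad}]
In \eqref{eq:system}, choose the $w_i'$ freely and count the $w_i$ by Lemma~\ref{lem:count}. The integral is $O(W^{2n(2-b)-\sum z_m})$. With $g_m=z_m-1+2b$, it is therefore enough to find $n\le n_*$ such that
\begin{equation}\label{eq:need}
E:=\sum_{m\le n}g_m-(A+b-u)\ge0 .
\end{equation}
If $t_m\ge1-u$, then $z_m=2-b$ and $g_m=1+b$. If this holds for all $m\le n_*$, take $n=n_*$.

Otherwise let $\nu$ be the number of $m$ with $t_m\ge1-u$. Take $n=\nu+1$ and write $t=t_n$, so that $t<1-u$ and $A=t+(2\nu+1)\sigma$. Since $u\le b$, the hypothesis $9b+5u<4$ implies
\[\sigma<\tfrac47,\qquad2b+5u<2,\qquad b+2u<1 .\]
By \eqref{eq:A} we have $t_2\ge3-3b-u\ge1-u$, so $\nu\ge2$.

If $t\ge1-2b$, then $z_n=t+1-b+u$, and
\[E=\nu(1-b-2u)-b+u\ge2-3\sigma>0 .\]
If $t<1-2b$, then $z_n\ge t+\sigma$. In this case $\nu\ge3$, because $t_3\ge3-5b-3u\ge1-2b$. Hence
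\[E\ge\nu(1-b-2u)-1+b+u\ge2-2b-5u>0 .\qedhere\]
\end{proof}

\section{Mean values for a single arc}\label{sec:narrow}

In the remaining range a single arc is short enough to be treated by itself.

\begin{proposition}\label{prop:narrow}
Suppose that $9b+5u\ge4$. There is an exponent $2\le p\lesssim1$ such that, for every arc $\tau$ of scale $b$ and every $\eps'>0$,
\[\int_{[-1,1]^{k+1}}|S_\tau|^p\,da\lesssim_{\eps'}W^{3p/2-A-b+u+\eps'}.\]
\end{proposition}

We use cancellation in $x$ only. Fix one of the $O(W^{1-u})$ values of $y$. The corresponding $x$ lie in an interval $J$ of length $O(W^{1-\beta_0})$, where $\beta_0=b-u$. For $J'\subset J$, let $T_{J'}$ be the part of $S_\tau$ with this $y$ and with $x\in J'$. Write $\|T\|_p=\|\omega T\|_{L^p(\R^{k+1})}$. We use $\lessapprox$ for inequalities which hold up to a factor $O_{\eps'}(W^{\eps'})$, for every $\eps'>0$.

The phase of $T_J$ is
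\[\sum_ja_jB_j(x/W)^{1-2j},\qquad B_j=\lambda W(y/W)^{2j}\asymp W^{A-2uj}.\]
The curve $\Gamma_d(t)=(t,t^{-1},\dots,t^{3-2d})$, $1\le t\le2$, is nondegenerate in $\R^d$. As a function of the variables $B_ja_j$ with $j<d$, the product $\omega T_J$ has Fourier support within $O(1/B_{d-1})$ of this curve. Put
\[p_d=d(d+1),\qquad\beta_d=\frac{A-2u(d-1)}d .\]
Theorem~\ref{thm:bdg}, with Minkowski's inequality in the remaining variables, now gives the following. If $\beta\le\beta_d$, and $J$ is divided into intervals $J'$ of length $\asymp W^{1-\beta}$, then
\begin{equation}\label{eq:dec}
\|T_J\|_{p_d}\lessapprox\Big(\sum_{J'}\|T_{J'}\|_{p_d}^2\Big)^{1/2}.
\end{equation}

Let $D\ge3$ be the least integer with $\beta_{D+1}<1$. Then $D\le A\le k$, so the parameters $a_0,\dots,a_D$ are available.

\begin{lemma}\label{lem:sqrt}
For every interval $J'\subset J$ we have $\|T_{J'}\|_{p_D}\lessapprox(\#J')^{1/2}$, where $\#J'$ is the number of integers in $J'$.
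\end{lemma}

\begin{proof}
If $D\ge4$, then $\beta_D\ge1$, and \eqref{eq:dec} decouples the sum into single terms.

Let $D=3$, so that $p_D=12$. By \eqref{eq:A}, $\beta_3\ge(3-2u)/3\ge\frac23$. So \eqref{eq:dec} reduces us to the case in which $J'$ has length at most $c_0W^{1/3}$, for a small constant $c_0$. The equations $j=0,1$ of \eqref{eq:system} imply
\[\sum_{i\le6}(x_i-x_i')=0,\qquad\Big|\sum_{i\le6}\Big(\frac1{x_i}-\frac1{x_i'}\Big)\Big|\lesssim\frac1{\Lambda y^2}\lesssim W^{-4}.\]
Expand $1/x$ to second order about a point of $J'$. The cubic error is $O(c_0^3W^{-3})$, so
\[\Big|\sum_{i\le6}(x_i^2-x_i'^2)\Big|\lesssim W^{-1}+c_0^3 .\]
The left side is an integer, and must therefore vanish.

It follows that $\sum_{i\le6}(\Gamma(x_i/W)-\Gamma(x_i'/W))=O(W^{-3})$, where $\Gamma(t)=(t,t^2,1/t)$. This curve is nondegenerate. Theorem~\ref{thm:bdg} with $d=3$ and $\delta=1/W$ shows that the number of such $12$-tuples is $\lessapprox(\#J')^6$.
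\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:narrow}]
Put $d=D+1$ and $\beta=\beta_d<1$. Note that $p_d=p_D+2d$. Set
\[\zeta=d\beta-d(1-\sigma)=A+2u-d(1+u-b).\]
We claim that, for either $p=p_d$ or $p=p_D$,
\begin{equation}\label{eq:claim}
\|S_\tau\|_p^p\lessapprox W^{3p/2-p_D\sigma/2-\zeta}.
\end{equation}

Suppose first that $\beta\ge\beta_0$, and take $p=p_d$. For intervals $J'$ of length $W^{1-\beta}$, Lemma~\ref{lem:sqrt} and the trivial bound give
\[\|T_{J'}\|_p^p\lessapprox W^{(1-\beta)(p-p_D/2)}.\]
Apply \eqref{eq:dec}, and then sum over $y$ by the triangle inequality. We find that $\|S_\tau\|_p^p\lessapprox W^Z$, where
\[Z=(1-u)p+\frac{(\beta-\beta_0)p}2+(1-\beta)\Big(p-\frac{p_D}2\Big)=\frac{3p}2-\frac{p_D\sigma}2-\zeta .\]

If instead $\beta<\beta_0$, then $\zeta<d(2b-1)\le0$, and we take $p=p_D$. Lemma~\ref{lem:sqrt} and the triangle inequality give
\[\|S_\tau\|_p\lessapprox W^{1-u+(1-\beta_0)/2}=W^{3/2-\sigma/2}.\]
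This proves \eqref{eq:claim} in both cases.

It remains to check that $p_D\sigma/2+\zeta\ge A+b-u$. This is the inequality
\[\tfrac12D(D+1)\sigma+Db-(D-2)u\ge D+1 .\]
For $D=3$ it is our hypothesis $9b+5u\ge4$. That hypothesis also implies $\sigma\ge\frac49$. Replacing $D$ by $D+1$ increases the left side by $(D+1)\sigma+b-u\ge\frac{16}9$, and the right side by $1$. So the inequality holds for all $D\ge3$.
\end{proof}

\section{Proof of the large values theorem}\label{sec:large}

Divide $[\eta,2\eta)$ into $M$ equal arcs, divide each of those into $M$ equal arcs, and continue. Stop at the first level where $b\ge\frac12$. The resulting tree has at most $1+\log W/\log M$ levels below its root, and a level of scale $b$ contains $W^{b-u}$ arcs. Put
\[V=W^{3/2}\Lambda^\eps.\]
We first remove a small set of parameters $a$. The rest of the argument is deterministic.

\subsection{The exceptional set}
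For $p\ge2$ and any $C^1$ function $\Phi$,
\begin{equation}\label{eq:sobolev}
\sup_{[\Lambda,2\Lambda]}|\Phi|^p\lesssim W\int_\Lambda^{2\Lambda}\big(|\Phi|^p+|W^{-1}\Phi'|^p\big)\,d\lambda .
\end{equation}
The function $W^{-1}\partial_\lambda S_\tau$ is a linear combination, with coefficients $1,a_0,\dots,a_k$, of sums of the same form as $S_\tau$. Their coefficients $c_w$ are bounded and do not depend on $a$. So Propositions~\ref{prop:broad} and~\ref{prop:narrow} apply to the derivatives as well. By \eqref{eq:sobolev}, we may insert a supremum over $\lambda$ inside either integral at the cost of a factor $\Lambda W\asymp W^A$.

Consider a level of scale $b\le\frac12$, and apply Chebyshev's inequality.
\begin{enumerate}
\item If $9b+5u\ge4$, remove the parameters for which $|S_\tau|>V$ for some $\lambda$ and some arc $\tau$ of this level. By Proposition~\ref{prop:narrow}, their measure is
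\[\lessapprox W^{b-u}\cdot W^A\cdot W^{3p/2-A-b+u}\,V^{-p}=\Lambda^{-p\eps}.\]
\item If $9b+5u<4$, let $n$ be as in Proposition~\ref{prop:broad}. Remove the parameters for which, for some $\lambda$, there are $n$ pairwise nonadjacent arcs of this level which have the same parent and all satisfy $|S_\tau|>V$. There are $O(W^{b-u})$ such $n$-tuples, so the measure removed is
\[\lesssim W^{b-u}\cdot W^A\cdot W^{3n-A-b+u}\,V^{-2n}=\Lambda^{-2n\eps}.\]
\end{enumerate}
There are $O(\log\Lambda)$ levels, so the total measure removed is $O(\Lambda^{-\eps})$.

\subsection{Induction up the tree}
Fix a remaining parameter $a$ and any $\lambda\in[\Lambda,2\Lambda]$. Let $U_i$ be the maximum of $|S_\tau|$ over the arcs of level $i$. At the last level, $U_i\lesssim W^{3/2}$ by \eqref{eq:trivial}. At a level of type (1), $U_i\le V$. If level $i+1$ is of either of these kinds, then $U_i\le MU_{i+1}\lesssim V$.

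Now suppose that level $i+1$ is of type (2), and let $\tau$ be an arc of level $i$. Call a child $\tau'$ of $\tau$ \emph{significant} if $|S_{\tau'}|\ge|S_\tau|/2M$. The other children contribute at most $|S_\tau|/2$ in total. If there are fewer than $2n_*$ significant children, it follows that $|S_\tau|\le4n_*U_{i+1}$. Otherwise some $n_*$ of them are pairwise nonadjacent. One of these has $|S_{\tau'}|\le V$, and so $|S_\tau|\le2MV$. Thus
\[U_i\le\max(4n_*U_{i+1},\,2MV).\]
Choose $M$ so large that $\log(4n_*)\le\eps\log M$. Iterating, we find that at every level
\[U_i\lesssim W^\eps V\lesssim W^{3/2}\Lambda^{3\eps/2}.\]

Finally, any interval $I\subset[\eta,2\eta)$ is a disjoint union of $O(\log\Lambda)$ arcs of the tree and at most two intervals of length $O(W^{-1/2})$. The latter are bounded by \eqref{eq:trivial}. Hence $|S_I|\le W^{3/2}\Lambda^{2\eps}$ for large $\Lambda$. This proves Theorem~\ref{thm:large}, and with it Theorems~\ref{thm:generic} and~\ref{thm:lattice}.\qed

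\appendix

\section{Background on exponential sums}\label{app:tools}

\begin{theorem}[Vaaler {\cite[Theorem A.6]{gk}}]\label{thm:vaaler}
For $X\ge1$ there are coefficients $|\alpha_x|\lesssim1/|x|$ and $|\alpha_x'|\lesssim1/X$ such that, for all real $t$,
\[\Big|\psi(t)-\sum_{1\le|x|\le X}\alpha_xe(xt)\Big|\le\sum_{|x|\le X}\alpha'_xe(xt).\]
\end{theorem}

\begin{theorem}[van der Corput {\cite[Lemma 3.6]{gk}}]\label{thm:vdc}
Let $\Phi$ be a real $C^4$ function on an interval $J\subset[N,2N]$, with $|\Phi''|\asymp FN^{-2}$, $|\Phi'''|\lesssim FN^{-3}$ and $|\Phi^{(4)}|\lesssim FN^{-4}$. Define $n_\nu$ by $\Phi'(n_\nu)=\nu$. Then
\[\sum_{n\in J}e(\Phi(n))=\sum_{\nu\in\Phi'(J)\cap\Z}\frac{e(\Phi(n_\nu)-\nu n_\nu\pm\frac18)}{|\Phi''(n_\nu)|^{1/2}}+O\big(NF^{-1/2}+\log(2+F/N)\big),\]
where the sign is that of $\Phi''$.
\end{theorem}

\begin{theorem}[Bourgain--Demeter--Guth {\cite[Theorem 1.2 and Section 7]{bdg}}]\label{thm:bdg}
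Let $\Gamma:[1,2]\to\R^d$ be smooth and nondegenerate, meaning that $\det(\Gamma',\dots,\Gamma^{(d)})$ never vanishes. Divide $[1,2]$ into intervals $I$ of length $\asymp\delta$. Suppose that each $f_I$ has Fourier support within $O(\delta^d)$ of $\Gamma(I)$. Then, for $p=d(d+1)$ and every $\eps>0$,
\[\Big\|\sum_If_I\Big\|_{L^p(\R^d)}\lesssim_\eps\delta^{-\eps}\Big(\sum_I\|f_I\|_{L^p(\R^d)}^2\Big)^{1/2}.\]
\end{theorem}

\section{Recovering the metric from its length function}\label{app:abel}

Let $G$ be a smooth even function close to $G_0$. Since $G''\ne0$, the formulas $c=-G'(\theta)$ and $\phi(c)=G(\theta)+\theta c$ define a smooth even function $\phi$ with $\phi''\ne0$. For the original metric, $\phi(r_0)=r_0$ and $\phi'(r_0)-1=-f(0)\ne0$. So the perturbed equation $\phi(r_0)=r_0$ has a unique nearby solution, which we take as the new $r_0$.

The function $-\phi'(r_0c)/c$ is smooth and even. It therefore equals $P(1-c^2)$ for some $P\in C^\infty[0,1]$. Differentiating \eqref{eq:phi}, we see that $q(v)=Q(v^2)$ produces the function $\phi$ if and only if
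\[P(z)=\frac1\pi\int_0^\pi Q(z\cos^2t)\,dt .\]
This Abel equation has the smooth solution
\[Q(z)=P(0)+2z\int_0^1P'\big(z(1-t^2)\big)\,dt,\]
as one checks on monomials and extends by density. The solution depends continuously on $G$. Hence $f=1+(1-v^2)q$ is uniformly close to the even part of the original $f$, and in particular it is positive. Thus \eqref{eq:metric} is a twist metric with length function $G$.

\end{document}
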